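\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Qu}{Qu}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\def\BD{\mathit{BD}}
\def\C{\mathcal C}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\G{\mathcal G}
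\def\K{\mathcal K}
\def\V{\mathcal V}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\one{\mathbf 1}
\newcommand{\abs}[1]{{\lvert#1\rvert}}

\begin{document}

\title{The BV formalism for $E_n$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  $E_n$-algebras in the category of Batalin-Vilkovisky algebras are
  identified with algebras over the Beilinson-Drinfeld operad $\BD_n$.
  Every classical field theory with two flat topological directions is
  then shown to have a BV quantization, which is functorial and
  compatible with tensor products. On a connected oriented manifold,
  all classical topological theories can be quantized if and only if
  the dimension is at least two and the rational Euler class vanishes.
\end{abstract}

\maketitle

\section*{Introduction}

In the Batalin-Vilkovisky (BV) formalism, classical observables form a
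differential graded (dg) commutative algebra with an odd Poisson
bracket. To quantize them is to deform the differential so that its
failure to be a derivation is $\hbar$ times the bracket. D.~Bashkirov
and A.~Voronov \cite{BV} studied linear brackets, for which this can
always be done. An $L_\infty$-algebra makes its symmetric algebra into
a homotopy BV algebra, and the resulting functor is left adjoint to
the functor of higher derived brackets. Nonlinear brackets meet
obstructions, called anomalies, and a basic problem of the subject is
to tell when these vanish. In field theory the problem is posed for
observables attached to the open subsets of a manifold $M$, see
\cite{CG}. We take it up for theories that are topological along $M$,
with no smoothness or finiteness assumption on the observables.

We first show that an $E_n$-algebra in BV algebras is the same thing
as an algebra over the operad $\BD_n$, which interpolates between
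$E_n$ and the shifted Poisson operad (Theorem~\ref{additivity}). Thus
BV quantization of a topological theory on $\R^n$ is exactly
deformation quantization of its local observables. We deduce that two
flat topological directions remove every anomaly: a classical theory
on $X\times\R^2$ which is topological along $\R^2$ has a quantization,
whatever it does along $X$ (Theorem~\ref{flat}). The main result is
global (Theorem~\ref{main}). \emph{On a connected oriented manifold of
positive dimension, every classical topological theory has a BV
quantization if and only if the dimension is at least two and the
rational Euler class is zero.} In that case quantum theories are
equivalent, as a symmetric monoidal category, to formal families of
classical ones. When the Euler class is not zero, the obstruction we
exhibit asks the bracket of local observables to be the derived
bracket of a BV operator.

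The classical limit of Theorem~\ref{additivity} is Poisson additivity,
due to P.~Safronov \cite{Saf} and, independently, N.~Rozenblyum. The
quantum statement is formulated in \cite[Section 5]{MS}. Rozenblyum
has announced a proof, which to our knowledge has not appeared. The
idea of looping a monoidal adjunction with Lie algebras, on which
Section~\ref{free} rests, is as far as we know also his; see
\cite[Chapter 6]{GR} and \cite{Kn} for its use with enveloping
algebras. Quantization of shifted Poisson algebras to
$\BD_n$-algebras by formality is the method of \cite{CPTVV}, and
T.~Johnson-Freyd \cite{JF} proposed a link between formality and BV
quantization. The absence of anomalies in the presence of two
topological directions was predicted by D.~Gaiotto, J.~Kulp and J.~Wu
\cite{GKW}. For holomorphic-topological action functionals on flat
space it was proved, by an analysis of Feynman integrals, in
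\cite{BG,WW}. Framing anomalies of AKSZ theories are studied in
\cite{EG}, and the role of unimodularity on closed surfaces is
familiar from the Poisson sigma model \cite{BZ}. A.~Khoroshkin and
T.~Willwacher \cite{KW} computed the action of $SO(n)$ on the real
model of $E_n$. We prove the vanishing we need directly, using only
the formality of $E_2$.

Section~\ref{theories} sets up the problem. In Section~\ref{free} we
use the adjunction of \cite{BV} to compute the free $E_n$-algebra in
BV algebras. Section~\ref{add} proves additivity,
Section~\ref{quant} treats flat space, and Section~\ref{manifolds}
contains the main theorem.

\subsection*{Conventions and notation}

The field $k$ has characteristic zero. Differentials raise degree, and
$V[1]^p=V^{p+1}$. Categories are $\infty$-categories unless they are
called ordinary, and our reference for them is \cite{HA}. Besides the
degree, we use an integer \emph{weight}, which contributes no signs.
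The variable $\hbar$ has degree $0$ and weight $1$, and all Lie and
Poisson brackets have weight $-1$. We write $\V$ for the derived
category of weight-graded dg $k[\hbar]$-modules and $\one$ for a
monoidal unit. The operad $P_n$ describes unital commutative algebras
with a Poisson bracket of degree $1-n$, and $E_n$ is the operad of
little $n$-discs, including its nullary operation. Manifolds are
smooth and have no boundary.

\section{BV algebras and field theories}
\label{theories}

We use the form of the notion of a BV algebra that is standard in
field theory \cite{BD,CG}.

\begin{df}
  A \emph{$\BD_0$-algebra} is a complex of $k[\hbar]$-modules with a
  unital graded commutative product and a Poisson bracket of degree
  one, such that $d1=0$, the differential is a derivation of the
  bracket, and
  \begin{equation}
  \label{bd}
  d(ab)=(da)b+(-1)^{\abs a}a\,db+(-1)^{\abs a}\hbar\{a,b\}.
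  \end{equation}
\end{df}

Setting $\hbar=0$ gives $P_0$-algebras. A dg BV algebra
$(V,\Delta_1,\Delta_2)$ gives the $\BD_0$-algebra $V[\hbar]$ with
$d=\Delta_1+\hbar\Delta_2$. In \cite{BV} the degree of $\hbar$ is two;
the conventions differ by shifting degrees by twice the weight. Both
$\BD_0$ and $P_n$ are Hopf operads, with grouplike product and
primitive bracket, so their algebras can be tensored. We will need to
keep track of this tensor product while the coefficients vary.

\begin{df}
  A \emph{base} is a presentably symmetric monoidal category $\C$ with
  a colimit-preserving symmetric monoidal functor $\V\to\C$. Bases
  form a cocomplete category, whose coproduct is the tensor product
  over $\V$. Morphisms of bases $\E\to\C$ and their monoidal
  transformations form a category $\Mor(\E,\C)$. A \emph{Hopf prop} is
  a cocommutative comonoid $\E$ in bases. For a Hopf prop,
  $\Mor(\E,\C)$ is a symmetric monoidal category, naturally in $\C$.
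\end{df}

Every base is enriched over $\V$. We write $\Hom$ for the enriched
Hom, $\map$ for the mapping spectrum, and $\Map$ for the mapping
space. Three bases will be used: the derived category $\D(k)$, on
which $\hbar$ acts by zero; the category $\K$ of $\hbar$-complete
complexes of $k[[\hbar]]$-modules; and the free base $\Sigma$ on one
object $x$. Weights are forgotten in the first two. The last one is
the category of symmetric sequences in $\V$, and $\Hom(x^{\otimes
r},N)$ is the $r$th term of $N$.

Extension of scalars along $k[\hbar]\to k[\hbar^{\pm1}]$, along
$k[\hbar]\to k$, and along the composite $k[\hbar]\to k\to k[\hbar]$
turns a Hopf prop $\E$ into
\[
\E[\hbar^{-1}],\qquad \E/\hbar,\qquad\text{and}\qquad \E^0,
\]
respectively. Thus $\E^0$ is the constant family with fiber
$\E/\hbar$. We have $(\E^0)^0=\E^0$ and
$\Mor(\E^0,\D(k))=\Mor(\E,\D(k))$.

A dg Hopf operad $P$ with components free over $k[\hbar]$ defines a
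Hopf prop $\E_P$, the derived category of modules over the prop
generated by $P$, and $\Mor(\E_P,\C)$ is the category $\Alg_P(\C)$ of
$P$-algebras. We use its standard properties, see \cite{Hin,PS}. The
forgetful functor is conservative and preserves limits and sifted
colimits, and free algebras are given by the usual formula. When $\C$
is one of the three bases above, $\Alg_P(\C)$ is obtained from strict
algebras by inverting quasi-isomorphisms. Put
\[
\BV_n(\C):=\Alg_{E_n}(\Alg_{\BD_0}(\C)).
\]

\begin{lm}
\label{corep}
  There is a Hopf prop $\E_n$ with an action of $O(n)$ and a natural
  symmetric monoidal equivalence $\BV_n(\C)\simeq\Mor(\E_n,\C)$. If
  $\hbar$ is invertible in $\C$, the forgetful functor
  $\BV_n(\C)\to\Alg_{E_n}(\C)$ is an equivalence.
\end{lm}

\begin{proof}
  For a small symmetric monoidal category $I$, consider the space of
  symmetric monoidal functors $I\to\Alg_{\BD_0}(\C)$ as a functor of
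  $\C$. If $I$ is free on an arrow, this functor is corepresented by
  the prop of the two-colored operad of morphisms of
  $\BD_0$-algebras. Every $I$ is an iterated colimit of copies of this
  one, so the functor is always corepresentable. Take $I$ to be the
  monoidal envelope of $E_n$. We get a base $\E_n$ corepresenting the
  space of objects of $\BV_n(\C)$, and the Yoneda lemma provides the
  comultiplication and the action. Both $\BV_n$ and $\Mor(\E_n,-)$
  commute with passing from $\C$ to the diagram categories
  $\C^{[m]}$. Hence they agree as categories.

  The free $\BD_0$-algebra on $V$ is the Chevalley-Eilenberg complex
  of the free Lie algebra on $V[-1]$, with the bracket multiplied by
  $\hbar$; see Theorem~\ref{adj} below. Once $\hbar$ is inverted, it
  is equivalent to $\one\oplus V$. So $\Alg_{\BD_0}(\C)$ becomes the
  symmetric monoidal category of objects under $\one$. An
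  $E_n$-algebra in the latter is just an $E_n$-algebra in $\C$.
\end{proof}

The same construction gives
$\Mor(\E_n^0,\C)\simeq\Alg_{E_n}(\Alg_{P_0}(\C))$.

For an $n$-manifold $M$, let $E_M$ be the operad of discs in $M$. Its
algebras in a symmetric monoidal category $\D$ are the locally
constant prefactorization algebras on the discs of $M$, and
\begin{equation}
\label{limit}
\Alg_{E_M}(\D)\simeq\lim_{p\in M}\Alg_{E_{T_pM}}(\D),
\end{equation}
where the limit is taken over the homotopy type of $M$, and $E_{T_pM}$
is the family of copies of $E_n$ associated with the tangent bundle\cite[Section 5.4.5]{HA}.

\begin{df}
  The categories of \emph{classical topological theories} on $M$, of
  their \emph{formal families}, and of \emph{quantum topological
  theories} are
  \begin{gather*}
  \Cl(M)=\Alg_{E_M}(\Alg_{P_0}(\D(k))),\qquad
  \Cl_\hbar(M)=\Alg_{E_M}(\Alg_{P_0}(\K)),\\
  \Qu(M)=\Alg_{E_M}(\Alg_{\BD_0}(\K)).
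  \end{gather*}
  A \emph{quantization} of a classical theory is a lift of it along
  the reduction $\Qu(M)\to\Cl(M)$ modulo $\hbar$.
\end{df}

\begin{rem}
  This is quantization of observables, in the sense of \cite{CG}. We
  do not assume that the classical theory comes from an action
  functional, and we do not claim that its quantization does.
\end{rem}

\section{From Lie algebras to $E_n$-algebras}
\label{free}

For a dg Lie algebra $\g$ over $k[\hbar]$, let $F(\g)$ be the
symmetric algebra $S(\g[1])$ with the Schouten bracket and the
differential $D_1+\hbar D_2$. Here $D_1$ is induced by the
differential of $\g$, and $D_2$ is the Chevalley-Eilenberg operator.
The following is the strict case \cite[4.1.8]{BD} of the adjunction
theorem of \cite{BV}, and it is the only case we need.

\begin{thm}[Beilinson-Drinfeld, Bashkirov-Voronov]
\label{adj}
  The functor $F$ from dg Lie algebras to $\BD_0$-algebras is left
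  adjoint to the functor $B\mapsto B[-1]$.
\end{thm}

Indeed, a Lie morphism $\g\to B[-1]$ extends uniquely to a morphism
$S(\g[1])\to B$ of Poisson algebras, which commutes with the
differentials by \eqref{bd}. Note also that $F(\g\times\h)=
F(\g)\otimes F(\h)$, so $F$ is symmetric monoidal.

\begin{ex}
  Let $k=\R$. Applying $F$ to the Lie algebras $\Omega_c(U)\otimes\g$
  of compactly supported forms and completing gives a quantum theory
  on any manifold. These are the theories with linear bracket. On
  $\R^n$ they are the higher enveloping algebras of \cite{Kn}.
\end{ex}

Fix $n\ge1$, and let $\lambda\in\V$ be the free module on a generator
of weight $-1$ and degree $1-n$. It is invertible, and for
$i,j\in\Z$ we have
\begin{equation}
\label{maps}
\map_\V(\lambda^j,\lambda^i)=
\begin{cases}
k[(i-j)(n-1)] & \text{if } i\ge j,\\
0 & \text{if } i<j.
\end{cases}
\end{equation}
After $\hbar$ is inverted, the first line holds for all $i$ and $j$.
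Call an object of $\V$ \emph{diagonal} if it is a finite direct sum of
powers of $\lambda$. For example, $P_n(r)[\hbar]$ is diagonal. The
spectra \eqref{maps} are connective, so every extension of diagonal
objects splits.

\begin{thm}
\label{pbw}
  The forgetful functor $U:\BV_n(\C)\to\C$ has a left adjoint $T$,
  which commutes with morphisms of bases. The terms of the symmetric
  sequence $O_n:=UT(x)\in\Sigma$ are
  \[
  O_n(r)\simeq P_n(r)[\hbar].
  \]
  In particular, they are diagonal.
\end{thm}

\begin{proof}
  First let $\C=\Sigma$. Represent algebras by strict ones with no
  $\hbar$-torsion. On these, both functors of Theorem~\ref{adj} and
  the tensor product preserve quasi-isomorphisms; for $F$, use the
  filtration by symmetric powers. We therefore get an adjunction
  between the Cartesian monoidal category $\Lie(\Sigma)$ and
  $\Alg_{\BD_0}(\Sigma)$ with a symmetric monoidal left adjoint. Such
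  an adjunction passes to $E_n$-algebras \cite[Section 7.3.2]{HA}:
  \[
  F:\Alg_{E_n}(\Lie(\Sigma))\rightleftarrows\BV_n(\Sigma).
  \]
  The loop functor $\Omega^n:\Lie(\Sigma)\to\Alg_{E_n}(\Lie(\Sigma))$
  is an equivalence, cf.\ \cite[Chapter 6]{GR}. Indeed, it and its
  left adjoint, the $n$-fold bar construction, are built from limits
  and sifted colimits. So they commute with the conservative forgetful
  functor to the stable category $\Sigma$, where they become the
  inverse shifts $[-n]$ and $[n]$.

  The composite of right adjoints
  \[
  \BV_n(\Sigma)\to\Alg_{E_n}(\Lie(\Sigma))\simeq\Lie(\Sigma)\to\Sigma
  \]
  sends $B$ to $U(B)[n-1]$. Writing $L$ for the free Lie algebra
  functor, we obtain
  \[
  T(V)=F\bigl(\Omega^nL(V[n-1])\bigr).
  \]
  Filter $UT(x)$ by symmetric powers. The $q$th quotient is
  $S^q\bigl(L(x[n-1])[1-n]\bigr)$. Its term of arity $r$ is the part
  of $P_n(r)[\hbar]$ spanned by products of $q$ Lie words, which is a
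  sum of copies of $\lambda^{r-q}$ and vanishes for $q>r$. The
  filtration of $O_n(r)$ therefore splits. It splits equivariantly for
  the symmetric group, as $k$ has characteristic zero.

  Now let $\varphi$ be a morphism of bases, with right adjoint
  $\varphi^R$. Since $\varphi$ preserves free $\BD_0$-algebras, the
  functor it induces on $\BD_0$-algebras has a right adjoint given by
  $\varphi^R$ on underlying objects. The induced functor is symmetric
  monoidal, so the same is true for $\BV_n$. Hence $\varphi$ carries a
  free algebra on $V$ to a free algebra on $\varphi(V)$. Every object
  of every base is the image of $x$ under a morphism from $\Sigma$,
  and the theorem follows.
\end{proof}

Let $A\in\E_n$ be the underlying object of the universal algebra.

\begin{coro}
\label{homs}
  The objects $\lambda^j\otimes A^{\otimes r}$, for $j\in\Z$ and
  $r\ge0$, are compact generators of $\E_n$, and
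  \[
  \Hom(A^{\otimes r},A^{\otimes s})\simeq
  \bigoplus_{f:\{1,\dots,r\}\to\{1,\dots,s\}}\;
  \bigotimes_{i=1}^s O_n\bigl(\abs{f^{-1}(i)}\bigr).
  \]
  The same holds for the prop $\E_P$ of an operad, with $P$ in place
  of $O_n$.
\end{coro}

\begin{proof}
  Let $\pi:\Sigma\to\E_n$ classify the object $A$, and let
  $\sigma:\E_n\to\Sigma$ classify the algebra $T(x)$. The map $x\to
  UT(x)$ is a transformation $\id\to\sigma\pi$. By Theorem~\ref{pbw},
  $\pi\sigma$ classifies $T(A)$, so the canonical map from $T(A)$ to
  the universal algebra is a transformation $\pi\sigma\to\id$. The
  triangle identities for $T$ and $U$ say that these make $\sigma$
  right adjoint to $\pi$. Since $\sigma$ preserves colimits, $\pi$
  preserves compact objects, and
  \[
  \Hom(A^{\otimes r},A^{\otimes s})\simeq
  \Hom(x^{\otimes r},O_n^{\otimes s}).
  \]
  This is the stated formula. Finally, the localizing subcategory
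  generated by the listed objects is a base which contains the
  universal algebra. So the identity of $\E_n$ factors through it.
\end{proof}

\section{Additivity}
\label{add}

Recall the higher Beilinson-Drinfeld operads \cite{CG,CPTVV,MS}. The
operad $\BD_1$ is the suboperad of $\Ass[\hbar^{\pm1}]$ generated over
$k[\hbar]$ by $\Ass$ and the bracket $\hbar^{-1}(ab-ba)$. For $n\ge2$,
the Hopf operad $\BD_n$ is the Rees construction of the Postnikov
filtration on the chains of $E_n$: the part of $\BD_n(r)$ of weight
$-j$ is the $j(n-1)$-connective cover of $C_*(E_n(r);k)$. In all cases
$\BD_n(r)$ is diagonal, $\BD_n/\hbar=P_n$, and inverting $\hbar$
returns the chains of $E_n$.

We will compare $\E_n$ with $\E_{\BD_n}$ by showing that, for
$n\ge2$, a prop with diagonal operations can be recovered after
$\hbar$ has been inverted. The mechanism is the one behind synthetic
spectra \cite{Pst}.

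\begin{df}
  A \emph{diagonal base} is a base $\E$ with a set $\G$ of compact
  objects, containing $\one$ and closed under tensor products, such
  that the objects $\lambda^j\otimes G$ with $G\in\G$ generate $\E$
  and all $\Hom(G,G')$ are diagonal. Let $\E^\flat\subset\E$ be the
  full subcategory of finite sums of the objects $\lambda^j\otimes G$.
  A morphism $\E\to\E'$ of diagonal bases is \emph{marked} if it
  carries $\E^\flat$ into $\E'^\flat$. A morphism
  $\E[\hbar^{-1}]\to\E'[\hbar^{-1}]$ is marked if it does the same for
  the essential images of these subcategories.
\end{df}

The base $\V$ is diagonal. So are $\E_n$ and $\E_{\BD_n}$, by
Corollary~\ref{homs}, with $\G$ the tensor powers of $A$. A tensor
product of diagonal bases is diagonal by the K\"unneth formula for
compact objects. The comultiplications of $\E_n$ and $\E_{\BD_n}$ send
$A$ to $A\boxtimes A$ and their counits send $A$ to $\one$, so these
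morphisms are marked.

\begin{lm}
\label{recover}
  Let $\E$ and $\E'$ be diagonal bases.
  \begin{enumerate}
  \item Restriction identifies morphisms of bases $\E\to\C$ with
    additive symmetric monoidal functors $\E^\flat\to\C$ extending the
    given functor on $\V^\flat$.
  \item If $n\ge2$, inverting $\hbar$ is an equivalence from the space
    of marked morphisms $\E\to\E'$ to the space of marked morphisms
    $\E[\hbar^{-1}]\to\E'[\hbar^{-1}]$.
  \end{enumerate}
\end{lm}

\begin{proof}
  Let $\mathcal P$ be the category of additive presheaves of spectra
  on $\E^\flat$. It is the free stable presentably symmetric monoidal
  category on the additive symmetric monoidal category $\E^\flat$, and
  the mapping spectra between representable presheaves are the
  connective spectra defined by the mapping spaces of $\E^\flat$, see
  \cite[Section 4.8.1]{HA} and \cite[Section C.1.5]{SAG}. By
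  \eqref{maps}, mapping spectra in $\E$ between objects of $\E^\flat$
  are connective. Thus $\mathcal P\to\E$ is fully faithful on a set of
  compact generators and sends them to compact generators. So it is an
  equivalence. Applying this to $\E$ and to $\V$ proves (1).

  If $n\ge2$, then by \eqref{maps} inverting $\hbar$ changes the
  mapping spectra between objects of $\E'^\flat$ only by adding
  negative homotopy groups. It does not change the mapping spaces, so
  $\E'^\flat\to\E'[\hbar^{-1}]$ is fully faithful. By (1), both spaces
  in (2) are now the space of additive symmetric monoidal functors
  $\E^\flat\to\E'^\flat$ under $\V^\flat$.
\end{proof}

Applying (2) to tensor powers gives the form in which we use the
lemma.
\begin{itemize}
\item[$(*)$] Let $n\ge2$, and let two Hopf props be diagonal bases
  with marked structure morphisms. Then a marked equivalence between
  their localizations at $\hbar$, as Hopf props, comes from an
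  equivalence between the Hopf props themselves.
\end{itemize}

\begin{thm}
\label{additivity}
  For all $m\ge0$ and $n\ge1$ there is an equivalence of symmetric
  monoidal categories
  \[
  \Alg_{E_n}(\Alg_{\BD_m}(\C))\simeq\Alg_{\BD_{m+n}}(\C),
  \]
  natural in the base $\C$ and preserving underlying objects. In
  particular, $\E_n\simeq\E_{\BD_n}$ and $\E_n^0\simeq\E_{P_n}$.
\end{thm}

\begin{proof}
  By Dunn additivity $E_n\otimes E_m\simeq E_{m+n}$
  \cite[Theorem 5.1.2.2]{HA}, it suffices to treat $m=0$. For $n\ge2$,
  Lemma~\ref{corep} identifies both $\E_n[\hbar^{-1}]$ and
  $\E_{\BD_n}[\hbar^{-1}]$ with the Hopf prop of $E_n$-algebras,
  preserving $A$. Now apply $(*)$.

  For $n=1$, the modules $O_1(r)$ are free and lie in degree zero. So
  $\E_1^\flat$ is an ordinary category, and by Lemma~\ref{corep} the
  $O_1(r)$ form a suboperad of $\Ass[\hbar^{\pm1}]$ containing $\Ass$.
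  The part of $O_1(2)$ of weight $-1$ is the sign representation, by
  Theorem~\ref{pbw}. It is therefore spanned by $\hbar^{-1}(ab-ba)$,
  and $O_1$ contains $\BD_1$. In each arity and weight both operads
  have the same finite dimension as $P_1[\hbar]$, so they are equal.
  By Corollary~\ref{homs}, $\E_1^\flat$ and $\E_{\BD_1}^\flat$ are the
  same ordinary symmetric monoidal category. Their comultiplications
  agree, because they do after the faithful operation of inverting
  $\hbar$. Lemma~\ref{recover}(1) finishes the proof.
\end{proof}

\section{Quantization}
\label{quant}

The only transcendental input of the paper is the following
consequence of the existence of a rational Drinfeld associator, see
\cite{Tam,Fre} and \cite[Theorem 5.5]{MS}.

\begin{thm}[Tamarkin, Fresse]
\label{formality}
  The chains of $E_2$ over $k$ are equivalent to $P_2$ as a Hopf
  operad with unit. Thus, for a $k$-linear presentably symmetric
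  monoidal category $\C$, there is a symmetric monoidal equivalence
  $\Alg_{E_2}(\C)\simeq\Alg_{P_2}(\C)$, natural in $\C$ and preserving
  underlying objects.
\end{thm}

\begin{prop}
\label{split}
  For $n\ge2$ there is an $O(n-2)$-equivariant equivalence of Hopf
  props $\E_n\simeq\E_n^0$.
\end{prop}

\begin{proof}
  Let $n=2$. The Hopf prop $\E_{P_2}$ of the operad $P_2[\hbar]$ is
  diagonal. Lemma~\ref{corep} and Theorem~\ref{formality} give a
  marked equivalence $\E_2[\hbar^{-1}]\simeq\E_{P_2}[\hbar^{-1}]$, so
  $\E_2\simeq\E_{P_2}$ by $(*)$. Since $\E_{P_2}=\E_{P_2}^0$, we get
  $\E_2\simeq\E_2^0$. In other words,
  \[
  \Alg_{E_2}(\Alg_{\BD_0}(\C))\simeq\Alg_{E_2}(\Alg_{P_0}(\C))
  \]
  as symmetric monoidal categories, naturally in $\C$. For general
  $n$, take $E_{n-2}$-algebras on both sides. Dunn's equivalence
  $E_{n-2}\otimes E_2\simeq E_n$ is $O(n-2)$-equivariant, because it
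  is given by taking products of embeddings
  \cite[Section 5.4.2]{HA}.
\end{proof}

The tangent bundle of an $n$-manifold $M$ and the action of $O(n)$ on
$\E_n$ define a family $\E_{TM}$ of Hopf props over the homotopy type
of $M$.

\begin{lm}
\label{normalize}
  Suppose that the families $\E_{TM}$ and $\E_{TM}^0$ are equivalent.
  Then there is a symmetric monoidal equivalence
  $\Cl_\hbar(M)\simeq\Qu(M)$ commuting with the reductions to
  $\Cl(M)$. In particular, the reduction $\Qu(M)\to\Cl(M)$ has a
  symmetric monoidal section.
\end{lm}

\begin{proof}
  Let $\alpha:\E_{TM}\to\E_{TM}^0$ be an equivalence. Then $\alpha^0$
  is an automorphism of $\E_{TM}^0$. Replacing $\alpha$ by
  $(\alpha^0)^{-1}\alpha$, we may assume that $\alpha^0=\id$. Apply
  $\Mor(-,\C)$ and take the limit \eqref{limit}. For $\C=\K$ we get an
  equivalence $\Cl_\hbar(M)\simeq\Qu(M)$. For $\C=\D(k)$ we get the
  identity of $\Cl(M)$, since $\alpha$ and $\alpha^0$ induce the same
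  functor there. Naturality for $\K\to\D(k)$ proves the first claim.
  The section is the extension of scalars $\Cl(M)\to\Cl_\hbar(M)$
  followed by the equivalence.
\end{proof}

Let $X$ be any topological space. By a \emph{classical theory on
$X\times M$, topological along $M$}, we mean a prefactorization
algebra on $X$ with values in $\Cl(M)$. It assigns a $P_0$-algebra to
each product of an open subset of $X$ and a disc in $M$, and no
condition is imposed along $X$. Quantum theories are defined in the
same way with $\Qu(M)$.

\begin{thm}
\label{flat}
  For $n\ge2$, every classical theory on $X\times\R^n$ which is
  topological along $\R^n$ has a quantization. It can be chosen to
  depend on the theory through a symmetric monoidal functor.
\end{thm}

\begin{proof}
  By Proposition~\ref{split} and Lemma~\ref{normalize}, the reduction
  $\Qu(\R^n)\to\Cl(\R^n)$ has a symmetric monoidal section. Compose
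  the given prefactorization algebra with it.
\end{proof}

\begin{rem}
  The reduction $\K\to\D(k)$ is conservative and preserves colimits
  and tensor products. So if the classical theory satisfies the
  descent axioms of a factorization algebra, then so does its
  quantization. The proof also works with the operad of open subsets
  of $X$ replaced by any operad. This includes theories with
  boundaries and defects that extend along $\R^n$.
\end{rem}

\section{Manifolds}
\label{manifolds}

\begin{thm}
\label{main}
  For a connected oriented manifold $M$ of dimension $n\ge1$, the
  following are equivalent.
  \begin{enumerate}
  \item Every classical topological theory on $M$ has a quantization.
  \item There is a symmetric monoidal equivalence
    $\Cl_\hbar(M)\simeq\Qu(M)$ commuting with reduction modulo
    $\hbar$.
  \item We have $n\ge2$, and the rational Euler class of $M$ vanishes;
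    that is, either $M$ is not compact or $\chi(M)=0$.
  \end{enumerate}
\end{thm}

Condition (3) holds in every odd dimension $n\ge3$. Note that the
Pontryagin classes of $M$ play no role.

\begin{coro}
  Suppose that $M$ satisfies \textup{(3)}. Then every classical theory
  on $X\times M$ which is topological along $M$ has a quantization.
  For every $B\in\Cl(M)$, the $P_0$-algebra $\int_MB$ of global
  observables is the reduction of a $\BD_0$-algebra over $k[[\hbar]]$.
\end{coro}

Indeed, the first statement follows from (2) as in Theorem~\ref{flat}.
The second holds because factorization homology is a sifted colimit of
tensor products \cite[Section 5.5]{HA}, and so commutes with
reduction.

The theorem will be proved after two lemmas and a proposition. We
write $\Aut(\E_n)$ for the automorphism space of the Hopf prop $\E_n$.

\begin{lm}
\label{aut}
  \begin{enumerate}
  \item The identity component of $\Aut(\E_n/\hbar)$ is contractible.
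    In particular, $SO(n)$ acts trivially on $\E_n/\hbar$ and on
    $\E_n^0$.
  \item For $i\ge2$, the group $\pi_i\Aut(\E_n)$ is a $\Q$-vector
    space.
  \end{enumerate}
\end{lm}

\begin{proof}
  Let $\E$ be $\E_n$ or $\E_n/\hbar$. The space of endomorphisms of
  the comonoid $\E$ is a limit of spaces of morphisms of bases
  $\E^{\otimes a}\to\E^{\otimes b}$. Such a morphism is an $a$-tuple
  of algebras in $\E^{\otimes b}$. At the identity endomorphism, each
  of these algebras is a tensor product $A_I$ of some of the $b$
  universal algebras. Hence the loop space $\Omega\Aut(\E)$ is a limit
  of products of automorphism spaces of the algebras $A_I$.

  (1) Modulo $\hbar$, the spectra \eqref{maps} become $k$ for $i=j$
  and $0$ otherwise. The proof of Lemma~\ref{recover}(1) still
  applies, and now $\E^\flat$ and $(\E^{\otimes b})^\flat$ are
  ordinary categories. So the automorphisms of the algebra $A_I$ are
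  monoidal automorphisms of a functor between ordinary categories.
  They form a set, and each is determined by its component at $A$. By
  Corollary~\ref{homs} this component is a scalar. It fixes the unit
  $\one\to A_I$, so it equals $1$. Thus $\Omega\Aut(\E)$ is
  contractible.

  (2) Consider the spaces $Z$ such that every map $S^i\to S^i$ of
  nonzero degree, $i\ge1$, induces a self-equivalence of
  $\Map(S^i,Z)$. This class contains the mapping spaces of $k$-linear
  categories and is closed under limits and under passing to unions of
  components. The forgetful functor $\BV_n(\C)\to\C$ is conservative
  and preserves sifted colimits, so every algebra is a geometric
  realization of free ones. Hence the class contains the mapping
  spaces of $\BV_n(\C)$, and therefore $\Omega\Aut(\E_n)$. The groups
  $\pi_i$, $i\ge1$, of a space in the class are uniquely divisible.
\end{proof}

By Lemma~\ref{aut}(1) and Theorem~\ref{additivity}, a classical
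topological theory on an oriented $n$-manifold is a local system of
$P_n$-algebras. In particular, each $P_n$-algebra defines a
\emph{constant} theory.

The next lemma is a standard fact of rational homotopy theory.

\begin{lm}
\label{null}
  Let $Y$ be a simply connected space whose homotopy groups are
  $\Q$-vector spaces. Let $f:N\to M$ be a map to a finite-dimensional
  CW complex which is injective on rational cohomology. If
  $\psi:M\to Y$ is a map such that $\psi f$ is null-homotopic, then
  $\psi$ is null-homotopic.
\end{lm}

\begin{proof}
  Suppose $\psi$ has been lifted to a map $\psi_j$ into the
  $(j-1)$-connected cover $Y\langle j\rangle$. The obstruction to
  lifting it further is the class $o\in H^j(M;\pi_jY)$ of the
  composite $M\to Y\langle j\rangle\to K(\pi_jY,j)$. Since $\psi f$ is
  null, $\psi_jf$ factors through the fiber $\Omega\tau_{<j}Y$ of
  $Y\langle j\rangle\to Y$. The map $\Omega\tau_{<j}Y\to K(\pi_jY,j)$
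  is a $k$-invariant of $\Omega Y$. It is null, because a connected
  rational loop space is a product of Eilenberg-MacLane spaces
  \cite[Appendix]{MM}. Thus $f^*o=0$, and so $o=0$. For $j>\dim M$ the
  lift $\psi_j$ is null-homotopic.
\end{proof}

The anomaly on the remaining manifolds is expressed by a derived
bracket.

\begin{prop}
\label{anomaly}
  Let $M$ be a closed connected oriented $n$-manifold with $n\ge2$ and
  $\chi(M)\ne0$. Let $B$ be a $P_n$-algebra with zero differential. If
  the constant theory $B$ has a quantization, then there is an
  operator $\Delta$ of degree $1-n$ on $B$ such that, for all
  homogeneous $a,b\in B$,
  \begin{equation}
  \label{derived}
  \pm\{a,b\}=\Delta(ab)-\Delta(a)b-(-1)^{\abs a}a\Delta(b).
  \end{equation}
\end{prop}

\begin{proof}
  Note that $n$ is even. Let $O$ be the local system
  $\Hom(A^{\otimes2},A)$ of binary operations of the family $\E_{TM}$.
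  Its fiber is $\one\oplus\lambda$. The submodule generated in
  negative weight gives a fiber sequence $\lambda\to O\to\one$, whose
  outer terms are constant because $M$ is oriented. By \eqref{maps}
  the sequence is classified by $\hbar c$ for some $c\in H^n(M;k)$.
  After $\hbar$ is inverted, $O$ becomes the system of chains on the
  unit tangent spheres, by Lemma~\ref{corep}. So $c$ is a nonzero
  multiple of the Euler class, and it spans $H^n(M;k)$.

  For a local system $N$ of complexes of $k[\hbar]$-modules, let
  $\kappa_N\in\Ext^1(N/\hbar,N/\hbar)$ be the class of the extension
  $N/\hbar^2$. These Bockstein classes commute with morphisms and
  satisfy the Leibniz rule on tensor products. A quantization of $B$
  provides a local system $B'$ and a morphism $\mu:O\otimes B'\otimes
  B'\to B'$. Modulo $\hbar$, the systems and the morphism are
  constant. The system $O/\hbar$ has a basis $m,\beta$, acting as the
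  product and the bracket, and $\kappa_O(m)=\pm c\beta$. The class
  $\kappa_{B'}$ lies in $\bigoplus_iH^i(M;k)\otimes\End^{1-i}(B)$.
  Write its component with $i=n$ as $c\otimes\Delta$. Evaluate the
  identity
  \[
  \kappa_{B'}\circ\mu=\mu\circ\kappa_{O\otimes B'\otimes B'}
  \]
  on $m\otimes a\otimes b$ and take the coefficient of $c$. This gives
  \eqref{derived}.
\end{proof}

Now we can prove Theorem~\ref{main}.

\begin{proof}
  The implication $(2)\Rightarrow(1)$ is clear.

  \smallskip\noindent
  $(3)\Rightarrow(2)$. It suffices to show that the family $\E_{TM}$
  is constant. Indeed, $\E_{TM}^0$ is then constant too, the fibers
  are equivalent by Proposition~\ref{split}, and Lemma~\ref{normalize}
  applies. If $n=2$ or $n=3$, then $M$ is parallelizable, and we are
  done. Assume that $n\ge4$.

  \smallskip\noindent
  \emph{Step} 1. Let $\varphi:BSO(n)\to B\Aut(\E_n)$ classify the
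  action. By Proposition~\ref{split} and Lemma~\ref{aut}(1), its
  restriction to $BSO(n-2)$ is null-homotopic. Both classifying spaces
  are simply connected, and $\pi_2BSO(n-2)\to\pi_2BSO(n)$ is onto. So
  $\varphi$ vanishes on $\pi_2$ and lifts to a map
  $\varphi':BSO(n)\to Y$, where $Y$ is the $2$-connected cover of
  $B\Aut(\E_n)$. The restriction of $\varphi'$ to $BSO(n-2)$ factors
  through the fiber of $Y\to B\Aut(\E_n)$. That fiber is a $1$-type,
  so the restriction is still null-homotopic. The homotopy groups of
  $Y$ are $\Q$-vector spaces by Lemma~\ref{aut}(2).

  \smallskip\noindent
  \emph{Step} 2. Let $f:N\to M$ be the bundle of orthonormal pairs of
  tangent vectors. We claim that $f$ is injective on rational
  cohomology. If $n$ is odd, the fiber is a simply connected Stiefel
  manifold with the rational homology of $S^{2n-3}$. So $f^*$ is
  injective in degrees up to $2n-3\ge n$. If $n$ is even, factor $f$
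  through the unit sphere bundle of $TM$. The two factors are the
  sphere bundles of $TM$ and of an oriented bundle of odd rank $n-1$.
  Both have zero rational Euler class, so the claim follows from the
  Gysin sequences.

  \smallskip\noindent
  \emph{Step} 3. Let $\psi:M\to Y$ be the composite of $\varphi'$ with
  the classifying map of $TM$. The bundle $f^*TM$ has a trivial
  summand of rank two. So $\psi f$ factors through $BSO(n-2)$ and is
  null-homotopic by Step~1. By Step~2 and Lemma~\ref{null}, $\psi$ is
  null-homotopic. Thus $\E_{TM}$ is constant.

  \smallskip\noindent
  $(1)\Rightarrow(3)$. For a Lie algebra $\g$, let
  $B_\g=k\oplus\g[1-n]$ be the $P_n$-algebra with the bracket of $\g$
  and zero product on $\g[1-n]$. We show that if (3) fails, one of
  these constant theories has no quantization.

  Suppose that $n\ge2$, that $M$ is closed, and that $\chi(M)\ne0$.
  Take $\g$ to be the Heisenberg algebra, with basis $a$, $b$,
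  $[a,b]$. An operator $\Delta$ of degree $1-n$ on $B_\g$ maps
  $\g[1-n]$ to $k$. Since $ab=0$, Equation~\eqref{derived} would make
  $[a,b]$ a linear combination of $a$ and $b$. So $B_\g$ has no
  quantization, by Proposition~\ref{anomaly}.

  For $n=1$ we use O.~Mathieu's example \cite{Mat}, with
  $\g=\mathfrak{so}_5$. By Theorem~\ref{additivity}, a stalk of a
  quantization of $B_\g$ would give an associative algebra $R$, free
  of rank $11$ over $k[[\hbar]]$, whose commutator divided by $\hbar$
  reduces to the bracket of $B_\g$. Extend scalars to an algebraic
  closure $K$ of $k((\hbar))$. The Lie algebra $R_K/K$ is semisimple,
  because the Killing form of $\g$ is nondegenerate. The radical of
  $R_K$ embeds in it as a nilpotent ideal, so the radical is zero.
  Likewise the center of $R_K$ is $K$. Hence $R_K$ is a matrix
  algebra, which is impossible in dimension $11$.
\end{proof}

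\begin{rem}
  On a closed manifold with $\chi(M)\ne0$, Proposition~\ref{anomaly}
  gives only a necessary condition for an individual theory to have a
  quantization. We have not determined exactly which theories have
  one, and we have not treated nonorientable manifolds.
\end{rem}

\end{document}
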